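\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{alphtheo}{Theorem}
\renewcommand{\thealphtheo}{\Alph{alphtheo}}
\theoremstyle{definition}
\newtheorem{alphconj}{Conjecture}
\renewcommand{\thealphconj}{\Alph{alphconj}}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exem}[theo]{Example}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\O{\mathcal{O}}
\def\bydef{\coloneqq}
\let\leq\leqslant\let\geq\geqslant
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\dm}{\det\nolimits_{\leq1}}
\DeclareMathOperator{\ord}{ord}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\Abs}{\lVert}{\rVert}

\begin{document}
\title{Orbifold hyperbolicity for hyperplanes of multiplicity two}
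\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study entire curves in $\P^n$ that are ramified over $q$ hyperplanes. We prove the orbifold Green--Griffiths--Lang conjecture for every arrangement in general position with multiplicities $2$, as soon as $q\geq169\,n\lceil\log_2 2n\rceil^2$. For a general arrangement with $q\geq2601\,n$, we show that all orbifold entire curves are constant; the linear order is optimal. This extends to all dimensions the theorem of Campana, Darondeau and Rousseau on eleven lines in the plane. The same method gives Second Main Theorems with truncation level one. It relies on auxiliary polynomials, which we obtain by applying the holomorphic Morse inequalities to random linear subspaces of codimension two.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Orbifold hyperplane arrangements}
The aim of this paper is to bound the number of hyperplanes over which an entire curve in $\P^n$ can be totally ramified. Throughout, $n\geq2$, and $H_1,\dotsc,H_q$ are $q\geq n+1$ hyperplanes \textsl{in general position}: no $n+1$ of them have a common point. We say that a property holds for a \textsl{general} arrangement if it holds on a nonempty Zariski open set of arrangements. Consider the orbifold divisor
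\[
  \Delta\bydef\sum_{i=1}^q\Bigl(1-\frac12\Bigr)H_i .
\]
Following Campana~\cite{Ca04}, a holomorphic map $f\colon\C\to\P^n$ is an \textsl{orbifold entire curve} of $(\P^n,\Delta)$ if its image lies in no $H_i$ and if every point of every divisor $f^*H_i$ has multiplicity at least $2$. A result on these curves applies \textit{a fortiori} to any orbifold multiplicities $m_i\geq2$. The pair is of general type exactly when $q\geq2n+3$, so the orbifold Green--Griffiths--Lang conjecture takes the following form.

\begin{alphconj}\label{conj}
  If $q\geq2n+3$, the nonconstant orbifold entire curves of $(\P^n,\Delta)$ all lie in one proper closed subvariety of $\P^n$.
\end{alphconj}

Our starting point is the following result, proved by means of orbifold symmetric differentials and McQuillan's theory of foliated surfaces.

\begin{theo}[Campana--Darondeau--Rousseau {\cite[Theorem~A]{CDR}}]\label{theo:CDR}
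  Conjecture~\ref{conj} holds for $n=2$ and $q\geq11$. For a general arrangement of $11$ lines, all orbifold entire curves are constant.
\end{theo}

The conjecture has since been settled for $n=2$: it follows from the sharp Second Main Theorem on surfaces of Guo, Hou and Xie~\cite[Theorem~1.2]{GHX2}, which builds on their proof of the Green--Griffiths--Lang conjecture in dimension two~\cite{GHX1}.

In higher dimension, Cartan's Second Main Theorem~\cite{Cartan} is truncated at level $n$, and gives information only for multiplicities greater than $n$. Darondeau and Rousseau~\cite{DR} proved the hyperbolicity of Fermat covers branched along $\binom{n+2}{2}$ general hyperplanes with multiplicity at least $2n+2$. D\'erand~\cite{Derand} lowered these bounds to $4n-2$ hyperplanes and multiplicity $2n$. The criteria of~\cite{CDDR} produce orbifold jet differentials, hence differential equations for the curves, and the Second Main Theorems with truncation level one of~\cite{HVX,BD} concern a general hypersurface of large degree. None of these results gives algebraic degeneracy for hyperplanes of multiplicity $2$ when $n\geq3$.

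\subsection{Main results}
We extend both assertions of Theorem~\ref{theo:CDR} to all dimensions, keeping the multiplicity equal to $2$. In Sect.~\ref{se:degeneracy} we prove the following statement, which needs no genericity assumption.

\begin{alphtheo}\label{theo:A}
  For any $q\geq169\,n\lceil\log_2 2n\rceil^2$ hyperplanes in general position, there is a proper closed subvariety $Z\subsetneq\P^n$ containing all nonconstant orbifold entire curves of $(\P^n,\Delta)$.
\end{alphtheo}

One cannot always take $Z$ empty, however large $q$ is (Example~\ref{exem:rnc}). For general arrangements one can, and the logarithm disappears (see Sect.~\ref{se:general}).

\begin{alphtheo}\label{theo:B}
  For a general arrangement of $q\geq2601\,n$ hyperplanes, every orbifold entire curve of $(\P^n,\Delta)$ is constant.
\end{alphtheo}

As an application, we obtain Kobayashi hyperbolic $n$-folds that are complete intersections of $O(n)$ diagonal quadrics (Corollary~\ref{coro:fermat}).

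The order of growth is optimal in Theorem~\ref{theo:B}, and optimal up to the logarithmic factor in Theorem~\ref{theo:A} (Example~\ref{exem:linear}). We do not reach the bound $2n+3$ of Conjecture~\ref{conj}. The constants have not been optimized, and for $n=2$ they are weaker than those quoted above.

Our estimates also apply to entire curves that are not orbifold. The notation of Nevanlinna theory is recalled in Sect.~\ref{se:nevanlinna}. Put
\[
  \delta\bydef8\sqrt{(2n+1)q}.
\]

\begin{alphtheo}\label{theo:C}
  \textup{(i)} For any $q$ hyperplanes in general position, there is a proper closed subvariety $Z\subsetneq\P^n$ such that every nonconstant entire curve $f$ not contained in $Z$ satisfies
  \[
    \bigl(q-2n-\lceil\log_2n\rceil\,\delta\bigr)\,T_f(r)\leq\sum_{i=1}^qN_1(r,f^*H_i)+S_f(r).
  \]
  \textup{(ii)} For a general arrangement, every nonconstant entire curve $f$ contained in no $H_i$ satisfies
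  \[
    (q-2n-2\delta)\,T_f(r)\leq\sum_{i=1}^qN_1(r,f^*H_i)+S_f(r).
  \]
\end{alphtheo}

\subsection{The tangency subspaces}
Let us now describe the method. Write $V\bydef\C^{n+1}$, let $L_i\in V^*$ be an equation of $H_i$, and set
\[
  \Sigma_i\bydef\{(x,v)\in V\times V\mid L_i(x)=L_i(v)=0\}.
\]
A curve $t\mapsto[x(t)]$ is tangent to $H_i$ when $(x,x')$ meets $\Sigma_i$. The idea of reaching truncation level one through an estimate along a locus of codimension two was used by Yamanoi~\cite{Yam04} on Abelian varieties. Here we need a polynomial of small degree that is very singular along all the $\Sigma_i$. It is supplied by the following bound on Waldschmidt constants, proved in Sect.~\ref{se:existence} (see~\cite{DHST} for the case of disjoint subspaces).

\begin{alphtheo}\label{theo:D}
  Let $M\geq2$ and $q\geq1$. There are integers $\kappa\geq1$ and $d\leq8\kappa\sqrt{Mq}$ such that, for any $q$ linear subspaces of codimension two in $\C^{M+1}$, some nonzero homogeneous polynomial of degree $d$ vanishes to order at least $\kappa$ along each of them.
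\end{alphtheo}

A count of parameters would only give $d/\kappa$ of order $M\sqrt q$, and hence a number of hyperplanes at least quadratic in $n$.

The remaining difficulty is that this polynomial may vanish identically along the lifted curve. For general arrangements we remove the difficulty with Siu's slanted vector fields~\cite{Siu04}. For arbitrary arrangements we differentiate in the variable $v$, and show that the first nonzero derivative retains part of the vanishing (Lemma~\ref{lemm:local}). Taking for $v$ the $j$th derivative of the curve, this lowers the truncation level from $2j$ to $j$. Starting from Cartan's level $n$, we reach level one in $\lceil\log_2n\rceil$ steps.

\section{Entire curves and hyperplanes}\label{se:nevanlinna}
\subsection{Nevanlinna theory}
We refer to~\cite{NW} for the classical results. Let $f\colon\C\to\P^n$ be a nonconstant entire curve and let $x\colon\C\to V\setminus\{0\}$ be a holomorphic lifting. The \textsl{height function} of $f$ and the \textsl{counting function} of an effective divisor $\Gamma$ on $\C$ are
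\[
  T_f(r)\bydef\int_0^{2\pi}\log\Abs{x(re^{i\theta})}\frac{\diff\theta}{2\pi}+O(1),
  \qquad
  N(r,\Gamma)\bydef\int_1^r\sum_{\abs t<s}\Gamma(t)\,\frac{\diff s}{s}.
\]
We write $N_k(r,\Gamma)\bydef N(r,\min(\Gamma,k))$. The symbol $S_f(r)$ stands for a quantity that is $O(\log^+T_f(r)+\log r)$ outside a set of radii of finite measure.

\begin{theo}[Cartan~\cite{Cartan}, Nochka~\cite{Nochka}]\label{theo:nochka}
  Suppose that $f(\C)$ lies in no $H_i$ and spans a subspace of dimension $k\geq1$. Then $(q-2n+k-1)T_f(r)\leq\sum_iN_k(r,f^*H_i)+S_f(r)$. In particular,
  \[
    (q-2n)\,T_f(r)\leq\sum_{i=1}^qN_n(r,f^*H_i)+S_f(r).
  \]
\end{theo}

\subsection{Zeros of differential polynomials}
The derivative $x^{(j)}$ depends on the lifting of $f$. For this reason we work with the whole family of operators
\[
  \nabla_cx\bydef x^{(j)}+c_1x^{(j-1)}+\dotsb+c_jx,\qquad c\in\C^j.
\]

\begin{prop}\label{prop:zeros}
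  Let $j\geq1$, let $Q$ be a homogeneous polynomial of degree $e$ on $V\times V$, and let $\Gamma$ be an effective divisor on $\C$. Suppose that the entire functions $Q(x,\nabla_cx)$, $c\in\C^j$, are not all identically zero, and that each of them vanishes to order at least $\Gamma(t)$ at every $t\in\C$. Then
  \[
    N(r,\Gamma)\leq e\,T_f(r)+S_f(r).
  \]
\end{prop}
\begin{proof}
  Expand $Q(x,\nabla_cx)=\sum_\alpha Q_\alpha(x,\dotsc,x^{(j)})\,c^\alpha$. The $Q_\alpha$ are homogeneous polynomials of degree $e$ that depend only on $Q$ and $j$. Order the monomials lexicographically, with $c_j>\dotsb>c_1$, and let $c^\alpha$ be the largest one whose coefficient $R\bydef Q_\alpha(x,\dotsc,x^{(j)})$ is not identically zero. The function $R$ is a linear combination of finitely many of the $Q(x,\nabla_cx)$, so its divisor is at least $\Gamma$.

  Let $g\not\equiv0$ be a coordinate of $x$, and put $y\bydef x/g$. By the Leibniz rule $\nabla_cx=g\,\nabla_{c'}y$, where $c'_a-c_a$ is an affine function of $c_1,\dotsc,c_{a-1}$ with meromorphic coefficients. Such a substitution preserves the leading monomial and the leading coefficient of a polynomial. Hence $R=g^eQ_\alpha(y,\dotsc,y^{(j)})$. Since $g\,y_b^{(l)}=x_b\,y_b^{(l)}/y_b$, we get
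  \[
    \log\abs R\leq e\log\Abs x+e\sum_{b\colon y_b\not\equiv0}\ \sum_{l=1}^j\log^+\abs[\big]{y_b^{(l)}/y_b}+O(1).
  \]
  The characteristic function of $y_b$ is at most $T_f(r)+O(1)$. We conclude by Jensen's formula and the Lemma on logarithmic derivatives.
\end{proof}

\subsection{Two examples}
\begin{exem}\label{exem:linear}
  The curve $[1:e^t:e^{t^2}:\dotsb:e^{t^n}]$ is Zariski dense and omits $n+1$ hyperplanes. So the conclusion of Theorem~\ref{theo:A} requires $q\geq n+2$. For $q=2n$, the line joining the points $H_1\cap\dotsb\cap H_n$ and $H_{n+1}\cap\dotsb\cap H_{2n}$ meets the arrangement only in these two points. So the conclusion of Theorem~\ref{theo:B} requires $q\geq2n+1$.
\end{exem}

\begin{exem}\label{exem:rnc}
  Let $V$ be the space of polynomials $F(X)$ of degree at most $n$, and let $L_i(F)\bydef F(a_i)$ for distinct $a_1,\dotsc,a_q\in\C$. These hyperplanes are in general position, and $t\mapsto[(X-t)^n]$ is a nonconstant orbifold entire curve, whatever $q$ is. General position alone thus never implies hyperbolicity.
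\end{exem}

\section{Existence of auxiliary polynomials}\label{se:existence}
In this section we prove Theorem~\ref{theo:D}. If $q\leq64M$, a product of $q$ linear forms will do, with $\kappa=1$. We therefore assume $q>64M$, and we put
\begin{equation}\label{eq:param}
  D\bydef8\sqrt{Mq},\qquad\tau\bydef2\sqrt{M/q},
  \qquad\text{so that}\qquad
  \tau<\tfrac14,\quad q\tau^2=4M,\quad D\tau=16M.
\end{equation}

For a hermitian matrix $R$, let $\dm R$ be $\det R$ if $R$ has at most one negative eigenvalue, and $0$ otherwise. This is a continuous function of $R$. We shall use the holomorphic Morse inequalities in the following form.

\begin{theo}[Demailly~\cite{Dem85}]\label{theo:morse}
  Let $\Theta$ be the curvature form of a smooth hermitian line bundle $\mathcal L$ on a compact complex manifold of dimension $M$. If the integral of $\Theta^M$ over the set where $\Theta$ has at most one negative eigenvalue is positive, then $\mathcal L$ is big.
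\end{theo}

Probabilistic estimates of this \textsl{Morse integral} were introduced by Demailly~\cite{Dem11}, who averaged over jets. We shall average over the subspaces.

\subsection{A random metric}
Let $\sigma_1,\dotsc,\sigma_q\colon\C^{M+1}\to\C^2$ be linear maps whose coefficients are independent complex Gaussian variables of mean $0$ and variance $1$. Almost surely they are surjective. Define functions on $\P^M$ and on $(0,\infty)$ by
\[
  s_i([z])\bydef\frac{\abs{\sigma_i(z)}^2}{\abs z^2},
  \qquad
  \chi(s)\bydef\log s+\int_0^s\frac{e^{-u/\tau}-1}{u}\diff u .
\]
Choose a smooth projective modification $\pi\colon\widetilde X\to\P^M$ on which the ideal generated by $\sigma_i$ becomes an invertible sheaf $\O(-E_i)$, for every $i$. The function $\chi(s)-\log s$ is smooth at $s=0$. Hence $\chi(s_i\circ\pi)-\log\abs{\varepsilon_i}^2$ is smooth for any local equation $\varepsilon_i$ of $E_i$. It follows that the form
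\[
  \Theta\bydef\frac{\sqrt{-1}}{2\pi}\,\partial\bar\partial\Bigl(D\log\abs z^2+\sum_{i=1}^q\chi(s_i)\Bigr),
\]
defined where no $s_i$ vanishes, extends smoothly to $\widetilde X$. It is the curvature of a smooth metric on the $\mathbb R$-line bundle $\pi^*\O(D)\otimes\O(-\sum_iE_i)$.

\begin{lemm}\label{lemm:curvature}
  At a fixed point of $\P^M$, in an orthonormal basis for the Fubini--Study form, $\Theta$ is given by the hermitian form $A-B$ on $\C^M$, where
  \[
    A(a)=D\abs a^2+\sum_{i=1}^q\frac{\psi_i}{s_i}\abs{\eta_i(a)}^2,
    \qquad
    B(a)=\sum_{i=1}^q\psi_i\Bigl(\abs a^2+\frac1\tau\abs{\xi_i(a)}^2\Bigr),
  \]
  and $\psi_i\bydef e^{-s_i/\tau}$. Here the $s_i$, $\xi_i$, $\eta_i$ are all independent, $s_i$ has density $se^{-s}$, and $\xi_i,\eta_i$ are standard Gaussian linear forms on $\C^M$.
\end{lemm}
\begin{proof}
  By unitary invariance we may work at the origin of the chart $z=(1,a)$. Dropping the index, write $\sigma(1,a)=p+b(a)$, with $p\in\C^2$ and $b$ linear. At the origin, $s=\abs p^2$ has density $se^{-s}$. Take a unitary basis of $\C^2$, depending only on $p$, in which $p=(\abs p,0)$, and write $b=(\xi,\eta)$. As $b$ is independent of $p$, the forms $\xi,\eta$ are standard Gaussian, independent of each other and of $p$. Now
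  \[
    \log s(a)=\log\Bigl(\abs[\big]{\abs p+\xi(a)}^2+\abs{\eta(a)}^2\Bigr)-\log(1+\abs a^2).
  \]
  At the origin, this function has $(1,0)$-differential $\xi/\sqrt s$ and Levi form $\abs{\eta(a)}^2/s-\abs a^2$. The first two derivatives of $\chi$ with respect to $\log s$ are $\psi$ and $-s\psi/\tau$. So the Levi form of $\chi(s)$ is $\psi\,(\abs{\eta(a)}^2/s-\abs a^2)-\psi\abs{\xi(a)}^2/\tau$.
\end{proof}

\subsection{The expected Morse integral}
Let $\Abs B$ be the largest eigenvalue of $B$, and put
\[
  \beta\bydef\frac{\Abs B}{D},
  \qquad
  W\bydef\prod_{i=1}^q\Bigl(1+\frac{M\psi_i}{Ds_i}\Bigr)\geq1.
\]

\begin{lemm}\label{lemm:moment}
  One has $\E\bigl[We^{8.4M\beta}\bigr]\leq e^{6.6M}$.
\end{lemm}
\begin{proof}
  Fix a unit vector $a\in\C^M$. The variables $\abs{\xi_i(a)}^2$ are exponential of mean $1$. Using $e^y\leq1/(1-y)$ and $\frac35(1+\tau)\leq\frac34$, we find
  \[
    \E\bigl[e^{\frac35\tau B(a)}\bigm|s_1,\dotsc,s_q\bigr]
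    =\prod_i\frac{e^{\frac35\tau\psi_i}}{1-\frac35\psi_i}
    \leq\prod_i\frac1{1-\frac34\psi_i}.
  \]
  In view of~\eqref{eq:param}, this gives
  \[
    \E\bigl[We^{\frac35\tau B(a)}\bigr]\leq\bigl(\E F(s_1/\tau)\bigr)^q,
    \qquad
    F(u)\bydef\frac{1+e^{-u}/(16u)}{1-\frac34e^{-u}}\geq1 .
  \]
  The density of $s_1/\tau$ is at most $\tau^2u$, and
  \begin{align*}
    \int_0^\infty(F(u)-1)\,u\diff u
    &=\int_0^\infty\frac{\frac34ue^{-u}+\frac1{16}e^{-u}}{1-\frac34e^{-u}}\diff u\\
    &=\sum_{k\geq1}\frac{(3/4)^k}{k^2}+\frac{\log4}{12}
    =0.978\ldots+0.115\ldots<\frac98 .
  \end{align*}
  Therefore $\E[We^{\frac35\tau B(a)}]\leq(1+\frac98\tau^2)^q\leq e^{4.5M}$.

  We now let $a$ vary. If $a_0$ is a unit eigenvector of $B$ for the eigenvalue $\Abs B$, then $B(a)\geq\Abs B\,\abs{\langle a,a_0\rangle}^2$. For the invariant probability measure $\diff a$ on the unit sphere, the set where $\abs{\langle a,a_0\rangle}^2\geq\frac78$ has measure $8^{1-M}$. Since $\frac78\cdot\frac35\tau\Abs B=8.4M\beta$, we obtain
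  \[
    e^{8.4M\beta}\leq8^M\int e^{\frac35\tau B(a)}\diff a .
  \]
  Multiply by $W$, take expectations, and use $\log8+4.5<6.6$.
\end{proof}

\begin{prop}\label{prop:positive}
  The variable $\dm(A-B)$ is integrable, and its expectation is positive.
\end{prop}
\begin{proof}
  Since $A(a)\geq D\abs a^2$ and $B\geq0$, the eigenvalues of $A-B$ with respect to $A$ lie in $[1-\beta,1]$. If $\beta<1$, their product is at least $(1-\beta)^M$. If exactly one of them is negative, their product is at least $1-\beta$. In all cases,
  \begin{equation}\label{eq:pointwise}
    \bigl((1-\beta)^+\bigr)^M-(\beta-1)^+\leq\frac{\dm(A-B)}{\det A}\leq1 .
  \end{equation}

  Let $A'$ be a hermitian form with $A'(a)\geq D\abs a^2$, let $\lambda\geq0$, and let $\eta$ be a standard Gaussian linear form. Then
  \[
    \E\det(A'+\lambda\abs\eta^2)=(1+\lambda\operatorname{tr}A'^{-1})\det A'\leq(1+\lambda M/D)\det A'.
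  \]
  Adding the terms of $A$ one at a time, we get $\E[\det A\mid s_1,\dotsc,s_q]\leq D^MW$. Moreover $A$ and $B$ are independent once the $s_i$ are given, and $\det A\geq D^M$. Thus~\eqref{eq:pointwise} and Lemma~\ref{lemm:moment} give the integrability, together with
  \[
    D^{-M}\,\E\dm(A-B)\geq\E\bigl[\bigl((1-\beta)^+\bigr)^M\bigr]-\E\bigl[W(\beta-1)^+\bigr].
  \]
  By Lemma~\ref{lemm:moment} and Jensen's inequality, $\E\beta\leq6.6/8.4=11/14$. By convexity, the first term on the right is then at least $(3/14)^M$. As $(\beta-1)^+\leq e^{8.4M(\beta-1)}$, the second is at most $e^{-1.8M}$. Finally $e^{-1.8}<0.17<3/14$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:D}]
  Up to a positive constant, the Morse integral of $\Theta$ is the integral of $\dm(A-B)$ over $\P^M$. By Proposition~\ref{prop:positive} and Fubini's theorem, it is positive for a set of $(\sigma_i)$ of positive measure. Fix such a choice. By continuity, the integral stays positive if we replace $D$ by a slightly smaller rational number $D'$, keeping $\tau$ unchanged. By Theorem~\ref{theo:morse}, some multiple $\pi^*\O(\kappa D')\otimes\O(-\kappa\sum_iE_i)$ has a nonzero section. This section is a homogeneous polynomial $P$ of degree $d=\kappa D'\leq\kappa D$, with $P=O(\abs{\sigma_i}^\kappa)$ on the unit sphere. So $P$ vanishes to order at least $\kappa$ along each $\ker\sigma_i$.

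  For fixed $(d,\kappa)$, the $q$-tuples of subspaces that admit such a polynomial form a Zariski closed subset of a product of Grassmannians, namely the projection of a closed incidence variety. We have shown that the union of these subsets over the countably many pairs with $d\leq\kappa D$ has positive measure. Hence one of them is the whole product.
\end{proof}

From now on, $d$ and $\kappa$ are the integers of Theorem~\ref{theo:D} for $M=2n+1$, so that
\begin{equation}\label{eq:delta}
  d/\kappa\leq\delta\leq\sqrt{160\,nq}<12.65\sqrt{nq}.
\end{equation}
We call a polynomial on $V\times V$ \textsl{admissible} if it is homogeneous and vanishes to order at least $\kappa$ along every $\Sigma_i$. If the forms $L_i$, $i\in I$, are linearly independent, an admissible polynomial $P$ satisfies
\begin{equation}\label{eq:product}
  P\in\bigcap_{i\in I}\bigl(L_i(x),L_i(v)\bigr)^\kappa=\prod_{i\in I}\bigl(L_i(x),L_i(v)\bigr)^\kappa,
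\end{equation}
because these are monomial ideals in disjoint sets of variables. By general position, this applies to any set of hyperplanes with a common point.

\section{Degeneracy of entire curves for arrangements in general position}\label{se:degeneracy}
In this section the arrangement is fixed, and $P$ is a nonzero admissible polynomial of degree $d$.

\subsection{The exceptional set}
The \textsl{initial form} of $P$ at a point is the lowest nonzero homogeneous term of its Taylor expansion there. Its degree is the multiplicity of $P$ at that point. The next lemma is a standard fact on multiplicities in families (see~\cite{EKL}); we include the proof.

\begin{lemm}\label{lemm:Z}
  There is a proper closed subvariety $Z_0\subsetneq\P^n$ such that, for all $[x]\notin Z_0$ and all $v\in V$, the initial form of $P$ at $(x,v)$ is not identically zero on $\{0\}\times V$.
\end{lemm}
\begin{proof}
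  The points of $V\times V$ at which the initial form vanishes on $\{0\}\times V$ make up a constructible set, stable under homotheties. We must show that its first projection is not dense. Suppose that it is. Then the set contains a smooth locally closed subvariety $S$ that dominates $V$, and along which $P$ has constant multiplicity $\mu\geq1$. By generic smoothness there is $p\in S$ with $T_pS+(\{0\}\times V)=V\times V$.

  Let $P_\mu$ be the initial form at $p$. The derivatives of $P$ of order $\mu-1$ vanish on $S$, so their differentials at $p$ vanish on $T_pS$. This means that $\partial_uP_\mu=0$ for all $u\in T_pS$. Thus $P_\mu$ is invariant under translation by $T_pS$ and vanishes on $\{0\}\times V$. Hence $P_\mu=0$, which is absurd.
\end{proof}

We set $Z\bydef Z_0\cup H_1\cup\dotsb\cup H_q$.

\subsection{A vanishing estimate for vertical derivatives}
For $w\in V$, let $\partial_w$ denote the derivative on $V\times V$ in the direction $(0,w)$. The bound in the following lemma does not depend on the number $\mu$ of differentiations, which may be much larger than $\kappa$.

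\begin{lemm}\label{lemm:local}
  Let $x,v\colon(\C,0)\to V$ be holomorphic germs, with $x(0)\neq0$ and $L_i(x)\not\equiv0$ for all $i$. Suppose that $P$ has multiplicity at least $\mu$ at $(x(t),v(t))$ for all $t$. Put
  \[
    m_i\bydef\ord L_i(x),\qquad p_i\bydef\ord L_i(v),\qquad I\bydef\{i\mid0<p_i<m_i\}.
  \]
  Then, for every $w\in V$ with $L_i(w)\neq0$ for all $i$,
  \[
    \ord\,(\partial_w^\mu P)(x,v)\geq\kappa\sum_{i\in I}\min(p_i,\,m_i-p_i).
  \]
\end{lemm}
\begin{proof}
  We shall restrict $P$ to a polynomial arc that leaves $(x,v)$ in the direction $(0,w)$ and then meets each $\Sigma_i$, $i\in I$, many times.

  Let $k$ be a positive common multiple of the $p_i$, $i\in I$. We work over the valuation ring $\Lambda\bydef\C[[t^{1/k}]]$, with $\ord t=1$, and over its fraction field $K$. For $i\in I$, put
  \[
    g_i\bydef\min(p_i,m_i-p_i),\qquad b_i\bydef kg_i/p_i\in\{1,\dotsc,k\}.
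  \]
  Choose $\rho_i\in\Lambda$ with $\rho_i^k=-L_i(v)/L_i(w)$, so that $\ord\rho_i=p_i/k$. Choose a set $U_i$ of $b_i$ distinct $k$th roots of unity. By Lagrange interpolation, there is a complex polynomial $h_i$ of degree less than $b_i$ with $\zeta^{k+1}h_i(\zeta)=1$ for all $\zeta\in U_i$. The forms $L_i$, $i\in I$, vanish at $x(0)\neq0$, so they are independent. Choose $e_i\in V$ with $L_i(e_i)=1$ and $L_{i'}(e_i)=0$ for $i'\in I\setminus\{i\}$. With a new variable $s$, define
  \[
    X(s)\bydef x-\sum_{i\in I}L_i(x)\,(s/\rho_i)^{k+1}h_i(s/\rho_i)\,e_i,
    \qquad
    Y(s)\bydef v+s^kw .
  \]
  The $i$th term of the sum has degree at most $k+b_i$ in $s$, so its coefficients have order at least
  \[
    m_i-(k+b_i)\,p_i/k=m_i-p_i-g_i\geq0.
  \]
  Hence $X$ and $Y$ have coefficients in $\Lambda$. Moreover $(X-x,Y-v)=s^k\bigl((0,w)+O(s)\bigr)$. By the assumption on the multiplicity, Taylor's formula gives
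  \[
    P(X(s),Y(s))=s^{k\mu}F(s),\qquad F\in\Lambda[s],\qquad F(0)=\frac1{\mu!}(\partial_w^\mu P)(x,v).
  \]

  For $i\in I$, the polynomials
  \begin{align*}
    L_i(X(s))&=L_i(x)\bigl(1-(s/\rho_i)^{k+1}h_i(s/\rho_i)\bigr),\\
    L_i(Y(s))&=L_i(w)(s^k-\rho_i^k)
  \end{align*}
  are both divisible in $K[s]$ by $G_i(s)\bydef\prod_{\zeta\in U_i}(s-\zeta\rho_i)$. By~\eqref{eq:product}, the polynomial $G\bydef\prod_{i\in I}G_i^\kappa$ divides $s^{k\mu}F$, and therefore divides $F$, since $G(0)\neq0$. As $G$ is monic with coefficients in $\Lambda$, the quotient $F/G$ belongs to $\Lambda[s]$. Consequently
  \[
    \ord F(0)\geq\ord G(0)=\kappa\sum_{i\in I}b_ip_i/k=\kappa\sum_{i\in I}g_i .\qedhere
  \]
\end{proof}

\subsection{Halving the truncation level}
\begin{prop}\label{prop:halving}
  Let $f$ be a nonconstant entire curve not contained in $Z$. For every $j\geq1$,
  \[
    \sum_{i=1}^q\bigl(N_{2j}(r,f^*H_i)-N_j(r,f^*H_i)\bigr)\leq\delta\,T_f(r)+S_f(r).
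  \]
\end{prop}
\begin{proof}
  Let $\mu$ be the least multiplicity of $P$ at the points $(x(t),\nabla_cx(t))$, for $(t,c)\in\C\times\C^j$. It is attained outside a proper analytic subset, hence at some $(t_0,c_0)$ with $f(t_0)\notin Z$. By Lemma~\ref{lemm:Z}, we can choose $w\in V$, with $L_i(w)\neq0$ for all $i$, such that $Q\bydef\partial_w^\mu P$ does not vanish at $(x(t_0),\nabla_{c_0}x(t_0))$. The polynomial $Q$ is homogeneous of degree $d-\mu\leq\kappa\delta$.

  Fix $t\in\C$ and $c\in\C^j$, and let $m_i\bydef\ord_tL_i(x)$. If $m_i>j$, then $L_i(\nabla_cx)$ has order exactly $p_i=m_i-j$ at $t$, and
  \[
    \min(p_i,m_i-p_i)=\min(m_i,2j)-\min(m_i,j).
  \]
  If $m_i\leq j$, the right-hand side is zero. So Lemma~\ref{lemm:local}, applied at $t$ with $v=\nabla_cx$, yields
  \[
    \ord_tQ(x,\nabla_cx)\geq\kappa\sum_{i=1}^q\bigl(\min(m_i,2j)-\min(m_i,j)\bigr).
  \]
  It remains to apply Proposition~\ref{prop:zeros} and to divide by $\kappa$.
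\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:C}\,\textup{(i)}]
  Let $\ell\bydef\lceil\log_2n\rceil$. Sum the inequalities of Proposition~\ref{prop:halving} for $j=1,2,4,\dotsc,2^{\ell-1}$. Since $2^\ell\geq n$, we get
  \[
    \sum_iN_n(r,f^*H_i)\leq\sum_iN_1(r,f^*H_i)+\ell\delta\,T_f(r)+S_f(r),
  \]
  and we conclude by Theorem~\ref{theo:nochka}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:A}]
  Let $f$ be a nonconstant orbifold entire curve not contained in $Z$. The curve $f\circ\exp$ has the same properties and is transcendental, so we may assume that $S_f(r)=o(T_f(r))$ outside a set of finite measure. As $f$ is orbifold, $N_2(r,f^*H_i)=2N_1(r,f^*H_i)$. Proposition~\ref{prop:halving} with $j=1$ thus gives $\sum_iN_1(r,f^*H_i)\leq\delta\,T_f(r)+S_f(r)$. Together with Theorem~\ref{theo:C}\,(i), this implies
  \[
    q-(\ell+1)\delta\leq2n,\qquad\text{where }\ell+1=\lceil\log_22n\rceil.
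  \]
  On the other hand, the hypothesis reads $q\geq13(\ell+1)\sqrt{nq}$. By~\eqref{eq:delta},
  \[
    q-(\ell+1)\delta\geq0.35\sqrt{nq}\geq0.35\cdot13\,n>2n,
  \]
  a contradiction.
\end{proof}

\begin{rema}
  The logarithm is only needed for curves whose contact orders spread over many dyadic intervals. If $f$ is nonconstant and not contained in $Z$, and if all its contact orders lie in $[2,2^k]$, the same proof gives $q\leq2n+(k+1)\delta$. So for any arrangement in general position, $169(k+1)^2n$ hyperplanes force such curves into $Z$.
\end{rema}

\section{Non-existence of orbifold entire curves for general arrangements}\label{se:general}
\subsection{Slanted vector fields}
We now let the arrangement vary. Following the strategy of Siu~\cite{Siu04}, we differentiate the auxiliary polynomial along vector fields on the total space of the family.

\begin{prop}\label{prop:slanted}
  A general arrangement has the following property. For all linearly independent $x,v\in V$ with $L_1(x)\dotsm L_q(x)\neq0$, there is an admissible polynomial $Q$ of degree at most $2d$ with $Q(x,v)\neq0$.
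\end{prop}
\begin{proof}
  Let $\mathcal A\bydef(V^*\setminus\{0\})^q$, with points $L=(L_1,\dotsc,L_q)$ and coordinates $L_{i,b}$. The kernel of $L_i$ is the image of $\bigwedge^2V$ under contraction with $L_i$. So the admissibility of a polynomial of degree $d$ is expressed by a homogeneous linear system whose entries are polynomials in $L$. By Theorem~\ref{theo:D}, this system has a nonzero solution for every $L\in\mathcal A$. It therefore has one over the field $\C(\mathcal A)$. Clearing denominators, we obtain a nonzero polynomial $\mathcal P(L,x,v)$, homogeneous of degree $d$ in $(x,v)$, such that $\mathcal P(L,\cdot,\cdot)$ is admissible for every $L$. We shall prove the property for all $L$ in general position with $\mathcal P(L,\cdot,\cdot)\neq0$.

  The equations $L_i(x)=L_i(v)=0$ define a submanifold $\mathcal S_i$ of $\mathcal A\times V\times V$, which is smooth over $\mathcal A$. A function thus vanishes to order $\kappa$ along $\mathcal S_i$ if and only if it does so on every fibre. Differentiation along a vector field tangent to $\mathcal S_i$ preserves this condition. Consider the following vector fields:
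  \begin{itemize}
    \item the fields $L_i(x)\,\partial/\partial L_{i,b}$, which raise the degree in $(x,v)$ by one;
    \item the infinitesimal generators of the action $(L,x,v)\mapsto(L\circ\gamma^{-1},\gamma x,\gamma v)$ of $\mathrm{GL}(V)$, which preserve this degree.
  \end{itemize}
  They are tangent to all of $\mathcal S_1,\dotsc,\mathcal S_q$. At a point $(L,x,v)$ as in the statement, the first ones span the tangent space of $\mathcal A$, and the second ones project onto that of $V\times V$. Together they span the whole tangent space.

  The multiplicity $\mu$ of $\mathcal P$ at this point is at most $d$, because $\mathcal P(L,\cdot,\cdot)$ is a nonzero polynomial of degree $d$. Applying $\mu$ suitably chosen fields of the list to $\mathcal P$, we obtain a polynomial that does not vanish at $(L,x,v)$. Its restriction to the fibre over $L$ is admissible, of degree at most $d+\mu\leq2d$.
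\end{proof}

\subsection{Hyperbolicity}
\begin{proof}[Proof of Theorem~\ref{theo:C}\,\textup{(ii)}]
  Since $f$ is nonconstant and lies in no $H_i$, Proposition~\ref{prop:slanted} applies to $(x(t_0),x'(t_0))$ for some $t_0$. It provides an admissible $Q$ of degree at most $2\kappa\delta$ with $Q(x,x')\not\equiv0$. Let $t,c\in\C$ and $m_i\bydef\ord_tL_i(x)$. By~\eqref{eq:product}, applied to the hyperplanes through $f(t)$,
  \[
    \ord_tQ(x,x'+cx)\geq\kappa\sum_i(m_i-1)^+ .
  \]
  Proposition~\ref{prop:zeros}, with $j=1$, then gives
  \begin{equation}\label{eq:ramification}
    \sum_{i=1}^q\bigl(N(r,f^*H_i)-N_1(r,f^*H_i)\bigr)\leq2\delta\,T_f(r)+S_f(r).
  \end{equation}
  The result follows from Theorem~\ref{theo:nochka}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:B}]
  Suppose that there is a nonconstant orbifold entire curve $f$. As before, we may take it transcendental. One has $N(r,f^*H_i)\leq2\bigl(N(r,f^*H_i)-N_1(r,f^*H_i)\bigr)$. So~\eqref{eq:ramification} and Theorem~\ref{theo:nochka} imply $q-4\delta\leq2n$. But $q\geq51\sqrt{nq}$ by hypothesis, and $4\delta<50.6\sqrt{nq}$ by~\eqref{eq:delta}. Hence $q-4\delta\geq0.4\cdot51\,n>2n$, a contradiction.
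\end{proof}

\subsection{Fermat covers}
For an integer $m\geq2$, the \textsl{Fermat cover} of the arrangement is
\[
  Y_m\bydef\bigl\{[y]\in\P^{q-1}\bigm|(y_1^m,\dotsc,y_q^m)\in(L_1,\dotsc,L_q)(V)\bigr\}.
\]
It is a smooth $n$-dimensional complete intersection of $q-n-1$ diagonal hypersurfaces of degree $m$. It comes with a finite map $Y_m\to\P^n$, ramified to order $m$ over each $H_i$.

\begin{coro}\label{coro:fermat}
  For a general arrangement of $q\geq2601\,n$ hyperplanes, $Y_m$ is Kobayashi hyperbolic for every $m\geq2$.
\end{coro}
\begin{proof}
  For a set $I$ of at most $n$ indices, the remaining hyperplanes cut out an arrangement in general position on $H_I\bydef\bigcap_{i\in I}H_i\cong\P^{n-\abs I}$. Every such arrangement arises in this way, and $q-\abs I\geq2601(n-\abs I)$. So, for a general arrangement in $\P^n$, Theorem~\ref{theo:B} holds on all the $H_I$ of dimension at least $2$.

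  Let $f\colon\C\to\P^n$ be the projection of an entire curve of $Y_m$, and let $I$ index the hyperplanes that contain its image. Then $f$ is an orbifold entire curve for the arrangement induced on $H_I$. If $\dim H_I\geq2$, it is constant by the above. If $\dim H_I=1$, it is constant because a nonconstant meromorphic function has at most four totally ramified values. The case of a point is trivial. As $Y_m\to\P^n$ is finite, every entire curve of $Y_m$ is constant, and Brody's theorem concludes the proof.
\end{proof}

\end{document}
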